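\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Planar Gaussian percolation without symmetry]{The percolation transition for planar \\ Gaussian fields without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the excursion sets of continuous stationary random fields on the plane. We prove that a centred Gaussian field has its percolation transition at level zero whenever its covariance is $o((\log\log|x|)^{-2})$. We assume no symmetry, no positivity of correlations, no smoothness and no non-degeneracy. If the covariance is $O((\log|x|)^{-1-\eta})$, then at non-zero levels the crossing probabilities of all quads tend to $0$ or $1$ faster than any power of the scale. The exponent $1$ is optimal.

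A single sharp transition also occurs for Lipschitz functions of several Gaussian fields, which have no self-duality. In the proof, Russo--Seymour--Welsh theory is replaced by a rigidity argument for the convex hulls of paths.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Level sets of planar Gaussian fields}

Let $f$ be a continuous stationary centred Gaussian field on $\R^2$, with covariance $\kappa(x)=\E[f(0)f(x)]$. The sets $\{f>0\}$ and $\{f<0\}$ have the same law, and in the plane a path in one of them blocks the other. This suggests that $\{f\ge\ell\}$ has an unbounded component if $\ell<0$ and none if $\ell>0$. The prediction goes back at least to Zallen and Scher \cite{ZS}. Its finer form, that the nodal set behaves like critical percolation, is the Bogomolny--Schmit conjecture \cite{BS} in the case of random waves.

Some decay of correlations is necessary: if $f$ depends only on $x_2$, then its level sets are unions of lines. The heuristic argument, however, uses neither the sign of $\kappa$ nor any invariance under rotations or reflections. Many natural fields have neither property. Examples are random waves whose energy is unevenly distributed among the directions.

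\subsection{RSW estimates and the role of symmetry}

Most rigorous work passes through Russo--Seymour--Welsh (RSW) estimates, which are lower bounds on the probability that a quad is crossed. Building on Tassion \cite{Tas}, Beffara and Gayet \cite{BG} proved them for the Bargmann--Fock field. Beliaev, Muirhead and Wigman \cite{BMW} proved them for the Kostlan ensemble and other ensembles on the sphere and torus. Their hypotheses include symmetry, asymptotically non-negative correlations and polynomial decay, and they raise the question of the optimal decay. The transition at level zero was then established in \cite{RV,MV} for symmetric fields with non-negative, rapidly decaying correlations. K\"ohler-Schindler and Tassion \cite{KT} have since shown that symmetry and positive association (the FKG inequality) suffice for RSW estimates.

When the FKG inequality is available, less symmetry is needed. Sheffield's non-coexistence theorem \cite{She} uses positive association and uniqueness of the infinite clusters. Bollob\'as and Riordan \cite{BR} developed an RSW theory, based on ellipses, for independent models with only central symmetry. Alexander \cite{Ale} proved that level lines are bounded for sufficiently regular fields with $\kappa\ge0$. For other fields his work leaves open a `treelike' alternative, with unbounded level lines on an interval of levels.

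\subsection{Fields without positive correlations}

Without the FKG inequality, stationarity and finite energy do not prevent two complementary sets from percolating \cite{HM}; see \cite{KK} for a recent result in the half-plane. The closest work to ours is that of Muirhead, Rivera and Vanneuville \cite{MRV}, on $C^3$ non-degenerate fields with $\kappa\to0$. For $\ell>0$ they prove the following.
\begin{itemize}
\item If $f$ has the symmetries of the square, then $\{f\ge\ell\}$ does not percolate.
\item If $f$ is isotropic and $\kappa(x)(\log\log|x|)^{2+\eta}\to0$ for some $\eta>0$, then $\{f\ge-\ell\}$ has a unique unbounded component.
\end{itemize}
Their proof uses a sprinkled RSW theory, for which symmetry is essential. They ask \cite[Section 1.5]{MRV} whether isotropy can be dropped, whether symmetry can be dropped altogether, and whether the result holds for rough fields.

\subsection{Statement of the principal result}

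We answer these three questions positively, under a decay condition slightly weaker than the one just quoted. A \emph{quad} $Q$ is a piecewise smooth Jordan domain with two disjoint boundary arcs. A set \emph{crosses} $Q$ if it contains a path in $Q$ joining the arcs.

\begin{theorem}[The transition at level zero]\label{t:main}
Let $f$ be a continuous stationary centred Gaussian field on $\R^2$, and let $\ell>0$.
\begin{enumerate}
\item Suppose that
\begin{equation}\label{e:weak}
\kappa(x)(\log\log|x|)^2\to0\qquad\text{as }|x|\to\infty.
\end{equation}
Then almost surely all components of $\{f\ge\ell\}$ are bounded, and $\{f\ge-\ell\}$ has exactly one unbounded component.
\item Suppose that, for some $\eta>0$,
\begin{equation}\label{e:strong}
\kappa(x)=O\big((\log|x|)^{-1-\eta}\big)\qquad\text{as }|x|\to\infty.
\end{equation}
Then for every quad $Q$ and every $A>0$, as $s\to\infty$,
\[
\P(\{f\ge\ell\}\text{ crosses }sQ)=O(s^{-A}),\qquad
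\P(\{f\ge-\ell\}\text{ crosses }sQ)=1-O(s^{-A}).
\]
\end{enumerate}
\end{theorem}

The second part fails for $\eta=0$.

\begin{example}\label{ex}
There are a smooth stationary centred Gaussian field with $0\le\kappa(x)=O(1/\log|x|)$ and a sequence $L_k\to\infty$ such that $\{f\ge1/2\}$ crosses $[0,L_k]^2$ from left to right with probability tending to one.
\end{example}

We do not treat the level $\ell=0$ itself. In particular, we do not prove RSW estimates or boundedness for the nodal lines of the random plane wave. Nor do we decide whether \eqref{e:weak} can be weakened to $\kappa\to0$.

\section{Outline of the paper}

We deduce Theorem \ref{t:main} together with a more general result on functions of Gaussian fields, Theorem \ref{t:gen}. The main ingredient of both is Theorem \ref{t:abs}, which concerns abstract random fields.

\subsection{The transition for functions of Gaussian fields}

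A \emph{path} is a continuous map from a compact interval, possibly a single point, to $\R^2$. We often identify it with its image. An \emph{ellipse} is always filled, closed and centred at the origin, and $B(r)$ is the closed centred disc of radius $r$. For a continuous stationary field $F$ and an ellipse $E$, set
\[
\pi^+_\ell(E)=\P\big(\{F\ge\ell\}\text{ contains a path from $E$ to }\partial(2E)\big).
\]
Define $\pi^-_\ell(E)$ in the same way with $\{F\le\ell\}$. Events of this kind are analytic subsets of $C(\R^2)$, and we work with the completed law of $F$.

\begin{theorem}[A single transition]\label{t:gen}
Let $f:\R^2\to\R^m$ be a continuous stationary centred Gaussian field, and put $\kappa(x)=\max_{i,j}|\E[f_i(0)f_j(x)]|$. Let $F=\Phi\circ f$, where $\Phi:\R^m\to\R$ is Lipschitz.
\begin{enumerate}
\item Under \eqref{e:weak}, for any $\ell_0<\ell$ at least one of the sets $\{F\le\ell_0\}$ and $\{F\ge\ell\}$ almost surely has only bounded components.
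\item Under \eqref{e:strong}, there is $\ell_c\in\R$ such that, for all $\delta,A>0$,
\begin{equation}\label{e:sharp}
\pi^+_{\ell_c+\delta}(B(R))+\pi^-_{\ell_c-\delta}(B(R))=O(R^{-A}).
\end{equation}
Almost surely $\{F\ge\ell\}$ has no unbounded component if $\ell>\ell_c$, and exactly one if $\ell<\ell_c$.
\end{enumerate}
\end{theorem}

This applies, for instance, to the modulus of a complex random wave and to the length of the gradient of a $C^1$ Gaussian field, provided the relevant covariances decay. It also gives off-critical crossing estimates in the setting of \cite{BMW}, on any surface. For spherical ensembles with isotropic limits, see \cite{MW}.

\begin{corollary}[Ensembles on surfaces]\label{c:surf}
Let $f_n$ be continuous centred Gaussian fields on a closed Riemannian surface, and let $s_n\to0$. Suppose that:
\begin{enumerate}
\item whenever $n_j\to\infty$, the fields $y\mapsto f_{n_j}(\exp_{x_j}(s_{n_j}y))$, written in any orthonormal coordinates at any points $x_j$, have a subsequence that converges in law in $C(\R^2)$ to a stationary field;
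\item for some $C,\eta,d_0>0$ we have $|\E[f_n(x)f_n(y)]|\le C(\log(2+d(x,y)/s_n))^{-1-\eta}$ whenever $d(x,y)\le d_0$.
\end{enumerate}
Then for all $\ell,A>0$, the probability that $\{f_n\ge\ell\}$ contains a path from the geodesic ball $B(x,s)$ to $\partial B(x,2s)$ is $O((s/s_n)^{-A})$, uniformly in $x$, in $s\ge s_n$ and in large $n$.
\end{corollary}

\subsection{Overview of the proof}

Following \cite{MRV}, we prove a sharp threshold result first and use planarity afterwards. The use of planarity is new, and has three steps. Suppose that $\{F\le\ell_0\}$ and $\{F\ge\ell\}$ both contain long paths, where $\ell_0<\ell$.
\begin{enumerate}
\item After a small change of level, a type of path that occurs at all occurs near every position. But two disjoint paths whose convex hulls have nearly the same perimeter and Steiner point have nearly the same hull. So the hull of a path in $\{F\ge\ell\}$ is nearly determined, up to translation, by its perimeter.
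\item A path whose sub-paths are rigid in this sense fills its hull. We iterate this through all scales, changing the Euclidean structure at each step. We find that a large path in suitable position enters a disc of fixed radius.
\item Among many translates, two must then meet in that disc. The union of two horizontal translates and the union of two vertical translates have incomparable hulls, which contradicts the first step.
\end{enumerate}

\subsection{Crossing estimates for abstract random fields}

Let $F$ be a continuous stationary random field on $\R^2$. By a \emph{family} we mean a non-empty Borel set $\Gamma$ of paths contained in a common bounded set. Let $\Cc_\ell(\Gamma)$ be the event that $F\ge\ell$ on some member of $\Gamma$. For $v\in\R^2$ put $\Gamma^v=\{\gamma+tv:\gamma\in\Gamma,\ |t|\le1\}$.

\begin{definition}\label{d:st}
The field $F$ \emph{has sharp thresholds} if for all $\delta,A>0$ there is $r$ such that, for every $|v|\ge r$, every level $\ell$ and every family $\Gamma$,
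\[
\P(\Cc_\ell(\Gamma))\ge(\log|v|)^{-A}\quad\Longrightarrow\quad
\P(\Cc_{\ell-\delta}(\Gamma^v))\ge1-(\log|v|)^{-A},
\]
and if the same is true of $-F$.

The set $\{F\ge\ell\}$ \emph{crosses ellipses uniformly} if $\inf_{E\supseteq B(r)}\pi^+_\ell(E)>0$ for some $r$. For $\{F\le\ell\}$ we use $\pi^-_\ell$ instead.
\end{definition}

\begin{theorem}[Abstract crossing estimates]\label{t:abs}
Suppose that $F$ has sharp thresholds and that $\{F\le\ell_0\}$ crosses ellipses uniformly. Then for every $\ell>\ell_0$:
\begin{enumerate}
\item[(a)] for every $A>0$, the probability that $\{F\ge\ell\}$ contains a path of diameter at least $L$ whose convex hull contains the origin is $O((\log L)^{-A})$;
\item[(b)] $\{F\ge\ell\}$ does not cross ellipses uniformly.
\end{enumerate}
\end{theorem}

\subsection{Summary of the remaining sections}

In section \ref{s:ded} we state two Gaussian estimates and combine them with Theorem \ref{t:abs} to prove all the other results. Theorem \ref{t:abs} is proved in section \ref{s:abs}, and the Gaussian estimates in section \ref{s:gauss}.

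\section{Proof of Theorems \ref{t:main} and \ref{t:gen}: the phase transition}\label{s:ded}

\subsection{Two Gaussian estimates}

Let $F=\Phi\circ f$ be as in Theorem \ref{t:gen}. After rescaling, each $f_i$ has variance at most one and $\Phi$ is $1$-Lipschitz for the maximum norm. Let $\bar\kappa$ be a positive non-increasing function with $\kappa(x)\le\bar\kappa(|x|)$, chosen to satisfy the same decay condition as $\kappa$.

\begin{proposition}[Sharp thresholds]\label{p:st}
Under \eqref{e:weak}, the field $F$ has sharp thresholds.
\end{proposition}

\begin{proposition}[Decoupling]\label{p:dec}
Let $\Gamma_1,\Gamma_2$ be families contained in compact sets at distance at least $d$ from each other. Then for all $\ell\in\R$ and $\delta>0$,
\[
\P\big(\Cc_\ell(\Gamma_1)\cap\Cc_\ell(\Gamma_2)\big)\le\prod_{i=1,2}\Big(\P(\Cc_{\ell-\delta}(\Gamma_i))+e^{-\delta^2/(4\bar\kappa(d))}\Big).
\]
\end{proposition}

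\subsection{A finite-size criterion}

The following standard renormalisation works equally well for ellipses of any eccentricity.

\begin{lemma}\label{l:fs}
Assume \eqref{e:strong}, and let $A\ge5$ and $\delta>0$. There is $r=r(A,\delta,\bar\kappa)$ such that, if $E\supseteq B(r)$ and $\pi^+_\ell(E)\le10^{-6A}$, then
\[
\pi^+_{\ell+\delta}(B(R))\le C_{E,A}\,R^{(1-A)/3}\qquad\text{for all }R\ge1.
\]
\end{lemma}

\begin{proof}
Put $\lambda_0=10^6$, $\lambda_{k+1}=\lambda_k^{3/2}$ and $E_k=(\lambda_k/\lambda_0)^2E$, so that $E_{k+1}=\lambda_kE_k$. Put
\[
\delta_k=2\big(A\,\bar\kappa(\lambda_kr/2)\log\lambda_k\big)^{1/2}.
\]
By \eqref{e:strong} and dominated convergence, $\sum_k\delta_k\le\delta$ if $r$ is large. Let $a_k$ be the value of $\pi^+(E_k)$ at level $\ell+\sum_{j<k}\delta_j$.

Each of the curves $\partial E_{k+1}$ and $\partial(2E_{k+1})$ is covered by at most $13\lambda_k$ translates $x+E_k$ centred on it. A path joining the two curves leads from $x+E_k$ to $x+\partial(2E_k)$ for one centre $x$ on each curve. The two sets $x+2E_k$ are at distance at least $\lambda_kr/2$. If $a_k\le\lambda_k^{-A}$, then Proposition \ref{p:dec} gives
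\[
a_{k+1}\le169\lambda_k^2(a_k+\lambda_k^{-A})^2\le676\lambda_k^{2-2A}\le\lambda_{k+1}^{-A}.
\]
Hence $a_k\le\lambda_k^{-A}$ for all $k$.

For large $R$, take the largest $k$ with $2\diam E_k<R$. Then $R\le C_E\lambda_k^3$, and $\partial B(R)$ is covered by $C_E\lambda_k$ translates of $E_k$. So $\pi^+_{\ell+\delta}(B(R))\le C_E\lambda_k^{1-A}$.
\end{proof}

\subsection{Concluding the proofs}

We use three standard facts from plane topology.
\begin{enumerate}
\item[(T1)] If a closed set has only bounded components, then every disc is surrounded by a circuit in its complement.
\item[(T2)] Given a quad and a closed set, either a path in the complement crosses the quad, or a connected subset of the closed set joins the other two boundary arcs within the quad.
\item[(T3)] If $\ell'<\ell$, any two points of a connected subset of $\{F\ge\ell\}$ are joined by a path in $\{F>\ell'\}$ that stays arbitrarily close to that subset.
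\end{enumerate}

\begin{lemma}\label{l:perc}
Suppose that conclusion (a) of Theorem \ref{t:abs} holds for all $\ell>\ell_0$. Then for each $\ell>\ell_0$, almost surely $\{F\ge\ell\}$ has only bounded components and $\{F\le\ell\}$ has exactly one unbounded component.
\end{lemma}

\begin{proof}
Let $\ell_0<\ell'<\ell$. An unbounded component of $\{F\ge\ell\}$ would give a rational point from which $\{F>\ell'\}$ contains paths of arbitrarily large diameter. By (a) and stationarity this has probability zero. By (T1), every disc is therefore surrounded by a circuit in $\{F<\ell\}$, so $\{F\le\ell\}$ has at most one unbounded component. If it had none, (T1) would give arbitrarily large circuits in $\{F>\ell\}$ around the origin, contrary to (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gen}]
(1) Suppose that $\{F\le\ell_0\}$ has an unbounded component with positive probability, and let $\ell_0<\ell'<\ell$. By stationarity, the origin lies in an unbounded component of the open set $\{F<\ell'\}$ with positive probability. Hence $\{F\le\ell'\}$ crosses ellipses uniformly. Now apply Proposition \ref{p:st}, Theorem \ref{t:abs}(a) and Lemma \ref{l:perc}.

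(2) With limits taken as $R\to\infty$, put
\[
\ell^+=\inf\{\ell:\pi^+_\ell(B(R))\to0\},\qquad \ell^-=\sup\{\ell:\pi^-_\ell(B(R))\to0\}.
\]
We apply Lemma \ref{l:fs}, with $A=5$, to $F$ and to $-F$. For a fixed $E$ its hypothesis holds at high enough levels, so $\ell^+<\infty$ and $\ell^->-\infty$. The lemma also shows that $\{F\ge\ell\}$ crosses ellipses uniformly when $\ell<\ell^+$, and that $\{F\le\ell\}$ does so when $\ell>\ell^-$. By Theorem \ref{t:abs}(b) we must have $\ell^+\le\ell^-$.

Choose a real number $\ell_c\in[\ell^+,\ell^-]$. Lemma \ref{l:fs}, now with arbitrary $A$, gives \eqref{e:sharp}. A path of diameter between $L$ and $2L$ whose hull contains the origin lies in $B(2L)$, which is covered by boundedly many discs of radius $L/5$. Summing over dyadic $L$, we see that \eqref{e:sharp} implies the hypothesis of Lemma \ref{l:perc} for $(F,\ell_c)$ and for $(-F,-\ell_c)$. This gives the last assertion.
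\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(1) Let $\ell_0>0$ and let $E$ be any ellipse. In linear coordinates that make $E$ the unit disc, take a square of side $5$. By (T2) and (T3), one of the sets $\{f\le\ell_0\}$ and $\{f\ge-\ell_0\}$ contains a path of diameter at least $5$ that meets the square. These two sets have the same law, and the square is covered by $16$ unit discs. Hence $\pi^-_{\ell_0}(E)\ge1/32$. By Proposition \ref{p:st}, Theorem \ref{t:abs}(a) holds for all $\ell>0$. We conclude by Lemma \ref{l:perc} and the symmetry $f\mapsto-f$.

(2) By part (1), the level $\ell_c$ of Theorem \ref{t:gen} is zero. If $\{f\ge\ell\}$ crosses $sQ$, then it contains a path of diameter at least $cs$ in $B(Cs)$, where $c$ and $C$ depend on $Q$. If $\{f\ge-\ell\}$ fails to cross $sQ$, then by (T2) and (T3) the set $\{f\le-\ell/2\}$ contains such a path. Both events have probability $O(s^{-A})$, by \eqref{e:sharp} and a covering.
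\end{proof}

\subsection{Proof of Corollary \ref{c:surf} and of Example \ref{ex}}

\begin{proof}[Proof of Corollary \ref{c:surf}]
The set $\mathcal L$ of limit laws in hypothesis (1) is compact. Its members are centred Gaussian and satisfy \eqref{e:strong} with a common $\bar\kappa$. Let $T_R$ be the supremum, over paths from $B(R)$ to $\partial B(2R)$, of the minimum of the field on the path. This is a continuous functional, so $\P(T_R\ge t)$ is upper semicontinuous in the law.

Fix $A\ge5$ and $\delta=\ell/4$, and take $r$ from Lemma \ref{l:fs}. By \eqref{e:sharp} and compactness, there are finitely many radii $R\ge r$ such that each law in $\mathcal L$ has $\P(T_R\ge\delta)<10^{-6A}$ for one of them. Lemma \ref{l:fs} then gives a single $R_1\ge r$ with $\P(T_{R_1}\ge3\delta)<10^{-6A}$ throughout $\mathcal L$. By hypothesis (1), for large $n$ the same bound holds for the rescaling of $f_n$ around every point.

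The proof of Proposition \ref{p:dec} uses only the bound on covariances between the two compact sets. The recursion in Lemma \ref{l:fs} uses only this and the covering of circles. So the recursion applies to the supremum over centres of the crossing probabilities of geodesic annuli, from radius $R_1s_n$ up to a small constant radius. The final covering step gives the bound $O((s/s_n)^{(1-A)/3})$ at level $4\delta$ for all $s\ge s_n$. Since $A$ is arbitrary, the result follows.
\end{proof}

\begin{proof}[Construction of Example \ref{ex}]
Let $g_0,g_1,\dots$ be independent centred Gaussian fields with covariance $e^{-|x|^2/2}$. For $L_1\ge3$ and $L_{k+1}\ge L_k^4$, put
\[
f=g_0+\sum_{k\ge1}f_k,\qquad f_k(x)=(\log L_k)^{-1/2}g_k\big(x_1/L_k^2,\ x_2/L_k^{1/2}\big).
\]
This field is smooth. The terms with $L_k^3\ge|x|$ contribute $O(1/\log|x|)$ to $\kappa(x)$, and the other terms contribute $O(\exp(-|x|^{2/3}/2))$.

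Let $Q_k=[0,L_k]^2$. The field $g_0+\sum_{j<k}f_j$ satisfies \eqref{e:sharp} with $\ell_c=0$. We may therefore choose $L_k$ so large that, with probability at least $1-1/k$, the set where this field is at most $-1/8$ has no connected subset of diameter at least $L_k^{1/3}$ in $Q_k$.

The maximum of $g_k$ on $\{0\}\times[0,L_k^{1/2}]$ is $(1+o(1))(\log L_k)^{1/2}$ in probability. Its gradient on $[0,1]\times[0,L_k^{1/2}]$ is $O((\log L_k)^{1/2})$ with probability tending to one. So, with probability tending to one, $f_k\ge3/4$ on some horizontal strip of height $cL_k^{1/2}$ across $Q_k$. Finally, $\E\sup_{Q_k}|\sum_{j>k}f_j|\to0$. By (T2), with probability tending to one the strip is crossed lengthwise by $\{f\ge1/2\}$.
\end{proof}

\section{Proof of Theorem \ref{t:abs}: rigidity of convex hulls}\label{s:abs}

\subsection{Two lemmas on convex hulls}

An ellipse $E$ is the unit ball of an inner product. When we work \emph{in the frame} $E$, norms, distances and angles refer to this inner product. The symbol $\diam$ always denotes the standard diameter, and $|K|$ denotes the standard area of a set $K$.

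Fix a frame. For a compact set $K$ and a unit vector $u$, let $h_K(u)=\max_{x\in K}\langle x,u\rangle$. Integrating over the unit circle, put
\[
p(K)=\frac1{2\pi}\int h_K(u)\,du,\qquad s(K)=\frac1\pi\int h_K(u)\,u\,du,\qquad \tilde h_K=h_K-\langle s(K),\cdot\rangle.
\]
We call $p(K)$ the \emph{size} of $K$; it is the perimeter of $\conv K$ divided by $2\pi$. The \emph{Steiner point} $s(K)$ lies in $\conv K$ and moves with $K$ under translations, so $\tilde h_K$ is translation invariant. The quantity $d(K,K')=\|h_K-h_{K'}\|_\infty$ is the Hausdorff distance between the hulls. Support functions add under Minkowski addition. See \cite{Sch} for these facts.

Two points of $K$ are at distance at most $\pi p(K)$. If $K\subseteq RE$, then $h_K$ is $R$-Lipschitz. If $K'\subseteq K\subseteq2000E$, then $h_K-h_{K'}\ge0$, and so
\begin{equation}\label{e:nested}
|s(K)-s(K')|\le2\big(p(K)-p(K')\big),\qquad d(K,K')^2\le C\big(p(K)-p(K')\big).
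\end{equation}
By continuity, if $0\le q\le p(\gamma)$ then the path $\gamma$ is the union of its sub-paths of size $q$.

In this section $c$, $C$ and the constants in $O(\cdot)$ are absolute, except where stated. The first lemma is a quantitative form of the Sturm--Hurwitz argument familiar from the four vertex theorem.

\begin{lemma}[Disjoint paths]\label{l:sh}
Let $\alpha,\beta\subseteq2000E$ be disjoint paths with
\[
|p(\alpha)-p(\beta)|+|s(\alpha)-s(\beta)|\le\zeta.
\]
Then $d(\alpha,\beta)\le C\zeta^{1/4}$.
\end{lemma}

\begin{proof}
Let $g=h_\alpha-h_\beta$. Suppose that $u_1,\dots,u_4$ are in cyclic order, with $g>0$ at $u_1,u_3$ and $g<0$ at $u_2,u_4$. Choose $x_i\in\alpha\cup\beta$ maximising $\langle\cdot,u_i\rangle$. Then $x_1,x_3\in\alpha$ and $x_2,x_4\in\beta$. Every point of the ray $x_i+\R_+u_i$ has $x_i$ as its nearest point in $\conv(\alpha\cup\beta)$. So $\alpha$ together with its two rays is disjoint from $\beta$ together with its two rays. These sets join alternating points of a large circle, which is impossible.

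It follows that $g\ge0$ on some arc and $g\le0$ on the complementary arc, where either arc may be empty. Choose a function $P(u)=\langle u,u_0\rangle-b$, with $|u_0|=1$ and $|b|\le1$, that has the same signs. Then
\[
\int|g||P|=\int gP\le C\zeta.
\]
If $M=\|g\|_\infty$, then $|g|\ge M/2$ on an arc of length $cM$. The set $\{|P|\le t\}$ has length $O(\sqrt t)$, so the integral of $|P|$ over that arc is at least $cM^3$. Hence $M^4\le C\zeta$.
\end{proof}

\begin{lemma}[Filling]\label{l:fill}
Let $0<\eps\le1$. Let $\gamma\subseteq300E$ be a path such that $\|\tilde h_J-\tilde h_{J'}\|_\infty\le2\eps$ for any two sub-paths $J,J'$ of equal size. Fix $0\le q\le p(\gamma)$, and let $Y(\gamma)$ be the set of Steiner points of the sub-paths of size $q$. Then every point of $\conv Y(\gamma)$ is within $C\eps^{1/4}$ of $Y(\gamma)$.
\end{lemma}

\begin{proof}
Let $\phi=\tilde h_{J'}$ for one sub-path $J'$ of size $q$. For a sub-path $J$ of size at least $q$, put $Z(J)=\conv Y(J)$. Since $J$ is the union of its sub-paths of size $q$,
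\begin{equation}\label{e:sum}
h_J=\phi+h_{Z(J)}+O(\eps).
\end{equation}
Let $(J_i)$ be all the sub-paths of $J$ of size $\max(q,p(J)-\sqrt\eps)$. Fix one of them, $J_0$, and put $z_i=s(J_i)-s(J_0)$. By \eqref{e:nested}, $|z_i|\le4\sqrt\eps$. We have $h_{J_i}=h_{J_0}+\langle z_i,\cdot\rangle+O(\eps)$ and $h_J=\sup_ih_{J_i}$. Together with \eqref{e:sum}, this gives
\[
d\big(Z(J_i),Z(J_0)+z_i\big)=O(\eps),\qquad d\big(Z(J),Z(J_0)+\conv\{z_i\}\big)=O(\eps).
\]

Let $y\in Z(\gamma)$. Choose $a\in Z(J_0)$ and a finite convex combination $z=\sum\lambda_iz_i$ with $|y-a-z|\le\dist(y,Z(J))+O(\eps)$. As in Maurey's averaging argument,
\[
\sum\lambda_i|y-a-z_i|^2=|y-a-z|^2+\sum\lambda_i|z_i-z|^2.
\]
So for some $i$ we have $\dist(y,Z(J_i))^2\le\dist(y,Z(J))^2+C\eps$.

Start from $J=\gamma$ and repeat this step. After $O(\eps^{-1/2})$ steps we reach a sub-path $J$ of size $q$ with $\dist(y,Z(J))^2\le C\sqrt\eps$. For such a sub-path, $Z(J)=\{s(J)\}\subseteq Y(\gamma)$ by \eqref{e:nested}.
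\end{proof}

\subsection{Rigidity in one frame}

From now on we assume the hypotheses of Theorem \ref{t:abs}. Fix $\ell>\ell_0$ and $A\ge9$, and put $\delta=(\ell-\ell_0)/4$. We call a path
\[
\text{\emph{white} if $F\le\ell_0+\delta$ on it,}\qquad
\text{\emph{dark} if $F>\ell_0+\delta$ on it,}\qquad
\text{\emph{black} if $F\ge\ell-\delta$ on it.}
\]
Black paths are dark, and dark paths are disjoint from white ones. Put $\eps(E)=(\log\diam E)^{-A}$.

\begin{proposition}[Rigidity]\label{p:rig}
There is $r_1$ such that the following holds for every $E\supseteq B(r_1)$. There are deterministic functions $(\psi_q)_{0\le q\le300}$, a deterministic number $q_*$, and an event $\Rc(E)$ of probability at least $1-\eps(E)$, such that for every realisation in $\Rc(E)$, in the frame $E$:
\begin{enumerate}
\item[(R1)] every dark path $\gamma\subseteq300E$ satisfies $\|\tilde h_\gamma-\psi_{p(\gamma)}\|_\infty\le\eps(E)$;
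\item[(R2)] every path in $\{F\ge\ell\}\cap40E$ has size at most $q_*+\eps(E)$;
\item[(R3)] for all $0\le q\le q_*$ and $y\in100E$, there is a black path of size $q$ whose Steiner point is within $\eps(E)$ of $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Here constants may depend on $A$ and on the law of $F$. Let $\zeta=\eps(E)^5$. Let $v$ be a vector along the major axis of $E$ with norm $\zeta$ in the frame $E$. If $r_1$ is large, its standard length is at least $(\diam E)^{1/2}$. We apply Definition \ref{d:st} with exponent $30A$. It shows that a family which occurs with probability at least $c\zeta^3$ occurs with probability at least $1-C\zeta^6$, once we allow translations by at most $\zeta$ and relax the level by $\delta$.

Take $q$ in $\zeta\mathbb Z\cap[0,300]$, take $u$ in a $\zeta$-net of the unit circle, and take $y$ in a $\zeta$-net of $300E$. There are $O(\zeta^{-4})$ such triples.

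We have $\pi^-_{\ell_0}(1000E)\ge c$. So with probability at least $c$, the set $\{F\le\ell_0\}\cap2000E$ contains a path of size greater than $300$, and hence one of size $q$. By the pigeonhole principle there are a point $y_0$ and a number $\psi_q(u)$ such that, with probability at least $c\zeta^3$, the set $\{F\le\ell_0\}$ contains a path $\beta$ with
\[
p(\beta)=q,\qquad|s(\beta)-y_0|\le\zeta,\qquad|\tilde h_\beta(u)-\psi_q(u)|\le\zeta.
\]
By stationarity, $y_0$ may be replaced by any point. Therefore, outside an event of probability $O(\zeta^2)$, for every triple $(q,u,y)$ there is a white path $\beta$ with
\[
p(\beta)=q,\qquad|s(\beta)-y|\le2\zeta,\qquad|\tilde h_\beta(u)-\psi_q(u)|\le\zeta.
\]

Extend $\psi$ to all $q$ and $u$ by rounding to the nets. Given a dark path $\gamma\subseteq300E$ and a direction $u$, take the white path $\beta$ of the triple obtained by rounding $(p(\gamma),u,s(\gamma))$. The two paths are disjoint, so Lemma \ref{l:sh} gives $|\tilde h_\gamma(u)-\psi_{p(\gamma)}(u)|\le C\zeta^{1/4}$. This proves (R1).

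Let $q_*$ be the largest non-negative multiple of $\zeta$ such that $\{F\ge\ell\}\cap40E$ contains a path of size $q_*$ with probability at least $\zeta$. If there is none, put $q_*=-\zeta$. Then (R2) fails with probability at most $\zeta$.

For each $q\le q_*$ in the net, the same pigeonhole argument applies to the paths of size $q$ in $\{F\ge\ell\}$ and their Steiner points. Outside an event of probability $O(\zeta^2)$, it gives a black path of size $q$ with Steiner point within $2\zeta$ of each $y$ in the net. For other $q$, round up, pass to a sub-path and use \eqref{e:nested}. This proves (R3).
\end{proof}

Since $\psi$ is deterministic, (R1) also compares paths from different realisations in $\Rc(E)$. Let $\gamma,\gamma'\subseteq300E$ be dark paths in two such realisations. Passing to a sub-path of $\gamma'$, we obtain
\begin{equation}\label{e:comp}
p(\gamma)\le p(\gamma')\quad\Longrightarrow\quad\gamma\text{ lies in a translate of }\conv\gamma'+2\eps(E)E.
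\end{equation}

\subsection{Descent through the scales}

Let $r_0\ge2r_1$ and $B_0=B(r_0)$. For a compact set $K$, write $\hat K=\conv K+B_0$.

\begin{proposition}[Paths are thin]\label{p:thin}
For every sufficiently large $r_0$ there is $L_0$ with the following property. If $E\supseteq B_0$ and $\diam E\ge L_0$, then for every realisation in $\Rc(E)$, every path $\gamma$ in $\{F\ge\ell\}\cap40E$ satisfies $|\hat\gamma|<|E|/200$.
\end{proposition}

\begin{proof}
By continuity of $F$, we can cover $2B_0$ by finitely many squares so that, with probability at least $3/4$, the oscillation of $F$ on each square is at most $\delta$. Let $N$ be the number of squares. It does not depend on $E$.

Suppose that one realisation in $\Rc(E)$ contains a path $\gamma$ violating the conclusion. Define $n$ by $|E|/800<2^n|B_0|\le|E|/400$. Since $E\supseteq B_0$, we can make $n$ as large as we like by increasing $L_0$. We shall construct deterministic compact convex sets $K_n,\dots,K_0$ with
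\[
|\hat K_k|=2^k|B_0|.
\]
In particular $K_0$ is a point.

Given $K_k$, John's theorem provides an ellipse $E_k$ such that a translate of $\hat K_k$ lies between $E_k$ and $2E_k$. For $k=0$ we take $E_0=B_0$. Then $2E_k\supseteq B_0$ and $\diam E_k\ge2^{k/2}r_0$. So for large $r_0$,
\[
\eps(E_k)\le\eps_k:=(k+\log r_0)^{-8},\qquad\text{and likewise}\quad\eps(E)\le\eps_n.
\]
The sum $\sum_k\eps_k^{1/4}$ tends to zero as $r_0\to\infty$. In particular, we may assume that
\[
\Omega_k=\Rc(E)\cap\Rc(E_n)\cap\dots\cap\Rc(E_k)
\]
has probability at least $1/2$.

For $x\in\hat K_k$, a \emph{$k$-path at $x$} is a black path $\alpha$ with $d(\alpha,K_k-x)\le\eps_k^{1/2}$ in the frame $E_k$. Such a path lies in $5E_k$. A $0$-path lies in $2B_0$.

\smallskip
\emph{Step 1: the top scale.} Let $K_n$ be the hull of a sub-path of $\gamma$, chosen so that $|\hat K_n|=2^n|B_0|$. We work in the frame $E$. Since $|\hat\gamma|-|\hat K_n|\ge|E|/400$, we have $d(\gamma,K_n)\ge c$. By \eqref{e:nested} and (R2), it follows that $p(K_n)\le p(\gamma)-c\le q_*$.

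Let $x\in\hat K_n$. On $\Rc(E)$, property (R3) gives a black path of size $p(K_n)$ with Steiner point within $\eps_n$ of $s(K_n)-x$. This path lies in $300E$, so by (R1) its hull is within $3\eps_n$ of $K_n-x$. Moreover $\hat K_n\subseteq41E$ has area at least $|E|/800$, which implies $E\subseteq CE_n$. Hence
\begin{equation}\label{e:top}
\text{on $\Rc(E)$ there is an $n$-path at every point of $\hat K_n$.}
\end{equation}

\smallskip
\emph{Step 2: one step down.} We construct $K_{k-1}$ so that the following holds on $\Rc(E_k)$, with an absolute constant $C_0$.
\begin{itemize}
\item[$(D_k)$] Let $\theta\in[1/2,1]$, and let $G\subseteq\hat K_{k-1}$ be a translate of $\theta\hat K_{k-1}$. Then there is a translate $G^+\subseteq\hat K_k$ of $(\theta-C_0\eps_k^{1/4})\hat K_k$ such that every $k$-path at a point of $G^+$ contains a $(k-1)$-path at a point of $G$.
\end{itemize}
We take $r_0$ so large that $C_0\sum_k\eps_k^{1/4}\le1/2$.

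Suppose that $K_n,\dots,K_k$ have been constructed, with $k\ge1$. Starting from $G=\hat K_k$, apply $(D_{k+1}),\dots,(D_n)$ and then \eqref{e:top}. This shows that every realisation in $\Omega_k$ contains a $k$-path. Fix one such realisation, and in it a $k$-path $\alpha_0$, at a point $x_0$. Since $|\hat\alpha_0|\ge(1-C\eps_k^{1/2})|\hat K_k|$, some sub-path of $\alpha_0$ has a hull $K_{k-1}$ with $|\hat K_{k-1}|=|\hat K_k|/2$.

To verify $(D_k)$, we work in the frame $E_k$ and write $\eps=\eps_k$. The set $\hat K_{k-1}$ lies in a translate of $3E_k$ and has area at least $|E_k|/2$. So $E_{k-1}\subseteq3E_k$ and $|E_{k-1}|\ge|E_k|/8$, whence
\begin{equation}\label{e:frames}
E_k\subseteq24E_{k-1}.
\end{equation}
Let $q=p(K_{k-1})$. As in Step 1, $q\le p(\alpha_0)-c$, so every $k$-path has size at least $q$.

Take any realisation in $\Rc(E_k)$ and any $k$-path $\alpha$ in it, at a point $x$. Put
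\[
W(\alpha)=\{s(J)-s(K_{k-1}):J\text{ is a sub-path of $\alpha$ of size }q\}.
\]
By (R1), the sub-path $J$ corresponding to $w\in W(\alpha)$ satisfies
\begin{equation}\label{e:window}
d(J,K_{k-1}+w)\le2\eps.
\end{equation}
These sub-paths cover $\alpha$, so $h_\alpha=h_{K_{k-1}}+h_{W(\alpha)}+O(\eps)$. Put $Z=\conv W(\alpha_0)+x_0$. Applying the last identity to $\alpha_0$ and to $\alpha$, we get
\begin{equation}\label{e:mink}
d(\hat K_k,\hat K_{k-1}+Z)=O(\eps^{1/2}),\qquad d(W(\alpha),Z-x)=O(\eps^{1/2}).
\end{equation}
By (R1), Lemma \ref{l:fill} applies to $\alpha$. So there is an absolute $C_1\ge1$ such that every point of $Z-x$ is within $C_1\eps^{1/4}$ of the set $W(\alpha)$ itself.

Now let $G$ be as in $(D_k)$, and put $\theta'=\theta-24C_1\eps^{1/4}$. By convexity and \eqref{e:frames}, there is a translate $G'$ of $\theta'\hat K_{k-1}$ with $G'+C_1\eps^{1/4}E_k\subseteq G$. The set $G'+Z$ has three properties.
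\begin{itemize}
\item It lies in $\hat K_k$. Indeed, its support function is at most $h_{\hat K_{k-1}+Z}-C_1\eps^{1/4}$, and \eqref{e:mink} applies.
\item It contains a translate of $\theta'(\hat K_{k-1}+Z)$. Since $\hat K_k$ contains a unit disc, \eqref{e:mink} shows that it therefore contains a translate of $\theta'(1-C\eps^{1/2})\hat K_k$.
\item Suppose that $\alpha$ is a $k$-path at $x=g+z$, with $g\in G'$ and $z\in Z$. Then $-g\in Z-x$, so some $w\in W(\alpha)$ has $|w+g|\le C_1\eps^{1/4}$. Thus $-w\in G$. By \eqref{e:window} and \eqref{e:frames}, the corresponding sub-path is a $(k-1)$-path at $-w$.
\end{itemize}
Together these prove $(D_k)$.

\smallskip
\emph{Step 3: the contradiction.} Fix a realisation in $\Omega_0$ for which $F$ oscillates by at most $\delta$ on each of the $N$ squares. Apply $(D_1),\dots,(D_n)$, starting from $G=\hat K_0$. We obtain a set $G^*\subseteq\hat K_n$ such that every $n$-path at a point of $G^*$ meets $2B_0$. In the frame $E_n$, the set $G^*$ contains a disc of radius $1/2$. Let $x_*$ be the centre of this disc. Let $e_1,e_2$ be an orthonormal basis, and let $w_i$ be the width of $K_n$ in the direction $e_i$.

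By \eqref{e:top} there are $n$-paths at the $N+1$ points $x_*+je_1/(2N)$, $0\le j\le N$. Two of them meet the same square. Join them by a segment in that square. On this segment $F\ge\ell-2\delta>\ell_0+\delta$, so the union is the image of a dark path $\beta_1\subseteq5E_n$. The segment does not change the hull of the union. Hence the width of $\beta_1$ is
\[
\text{at least }w_1+\tfrac1{2N}-2\eps_n^{1/2}\text{ in the direction }e_1,\qquad\text{at most }w_2+2\eps_n^{1/2}\text{ in the direction }e_2.
\]
Exchanging the indices $1$ and $2$ gives a second dark path $\beta_2$.

By \eqref{e:comp}, one of $\beta_1,\beta_2$ lies in a translate of the $2\eps_n$-neighbourhood of the hull of the other. This forces $1/(2N)\le4\eps_n^{1/2}+4\eps_n$, which is false for large $n$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{t:abs}}

Fix $r_0$ as in Proposition \ref{p:thin}, and let $L$ be large. We construct deterministic ellipses $D_0,D_1,\dots$, where $D_j$ has standard semi-axes $L$ and $b_j=2^{-j}L$. Thus $D_0=B(L)$. Call a path \emph{$j$-long} if it lies in $\{F\ge\ell\}\cap3D_j$ and has diameter at least $L/2$.

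If no realisation in $\Rc(D_j)$ contains a $j$-long path, we stop and put $j_*=j$. This happens at the latest when $r_0\le b_j<2r_0$. Indeed, a $j$-long path $\gamma$ would then have $|\hat\gamma|\ge Lr_0\ge|D_j|/(2\pi)$, contrary to Proposition \ref{p:thin}. So $j_*\le\log_2L$, and every $D_j$ contains $B_0$.

If we do not stop, we choose a $j$-long path $\gamma_j$ in some realisation in $\Rc(D_j)$. Let $a$ be the difference of two of its points at distance at least $L/2$, and let $D_{j+1}$ have its major axis along $a$. Since $a\in6D_j$, we have $D_{j+1}\subseteq13D_j$. We claim:
\begin{itemize}
\item[$(*)$] On $\Rc(D_j)$, every path $\gamma$ in $\{F\ge\ell\}\cap40D_j$ lies in a strip parallel to $a$ of standard width $b_{j+1}/2$.
\end{itemize}
To see this, let $H$ be the hull of whichever of $\gamma,\gamma_j$ has the larger size, and put $H'=H+2\eps(D_j)D_j$. By Proposition \ref{p:thin}, $|H'|\le|D_j|/100$. By \eqref{e:comp}, $H'$ contains translates of both paths. If $a'$ is the difference of two points of $\gamma$, then
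\[
|\det(a,a')|\le2|H'|\le\pi Lb_j/50.
\]
Dividing by $|a|\ge L/2$ proves $(*)$.

\smallskip
\emph{Proof of (a).} Suppose that $\Rc(D_j)$ holds for all $j\le j_*$. Let $\gamma$ be a path in $\{F\ge\ell\}$ with $L\le\diam\gamma\le2L$ and $0\in\conv\gamma$. Then $\gamma\subseteq B(2L)$, so $\gamma$ is $0$-long. If $\gamma$ is $j$-long and $j<j_*$, then the strip in $(*)$ contains the origin, so $\gamma$ is $(j+1)$-long. Hence $\gamma$ is $j_*$-long, which is impossible.

Such a path therefore exists with probability at most $(1+\log_2L)(\log L)^{-A}$. Summing over the scales $2^iL$ gives a bound of order $(\log L)^{2-A}$. Since $A$ was arbitrary, (a) follows.

\smallskip
\emph{Proof of (b).} Write $j=j_*$. Suppose that $\Rc(D_j)$ holds, and also $\Rc(D_{j-1})$ if $j\ge1$. Let $\gamma$ be a path in $\{F\ge\ell\}\cap2D_j$ from $D_j$ to $\partial(2D_j)$. Its endpoints are at distance at least one in the frame $D_j$. If $j=0$, then $\gamma$ is $0$-long. If $j\ge1$, then $\gamma\subseteq40D_{j-1}$, and $(*)$ bounds its extent along the minor axis of $D_j$ by $b_j/2$. Its extent along the major axis is then at least $L/2$, so $\gamma$ is $j$-long. Both cases are impossible.

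Hence $\pi^+_\ell(D_j)\le2(\log L)^{-A}$, with $D_j\supseteq B(r_0)$. Since $r_0$, and then $L$, can be taken arbitrarily large, (b) follows. \qed

\section{Proof of the Gaussian estimates}\label{s:gauss}

For a family $\Gamma$, let
\[
T_\Gamma(f)=\sup_{\gamma\in\Gamma}\ \min_{x\in\gamma}\Phi(f(x)).
\]
Then $\{T_\Gamma>\ell\}\subseteq\Cc_\ell(\Gamma)\subseteq\{T_\Gamma\ge\ell\}$. The functional $T_\Gamma$ depends on $f$ on a compact set, and is $1$-Lipschitz for the supremum norm.

Every functional $S$ with these two properties is a pointwise limit of smooth functions of finitely many values $f_i(x)$, with $x$ in the same compact set, which satisfy
\begin{equation}\label{e:lip}
\sum_{x,i}|\partial_{x,i}S|\le1.
\end{equation}
To obtain them, interpolate $f$ by a fine partition of unity and then mollify. We carry out the computations for these approximations. All bounds are independent of the number of coordinates.

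\subsection{Proof of Proposition \ref{p:st}}

Chatterjee \cite{Cha} showed how hypercontractivity gives concentration when the gradient is delocalised, and this was applied to crossing thresholds in \cite{MRV}. We obtain delocalisation by averaging over translations, as Benjamini, Kalai and Schramm \cite{BKS} did for first passage percolation. The step from variances to tails follows Gromov and Milman \cite{GM}.

We recall two standard results; see \cite{Cha}. Let $X$ be a centred Gaussian vector with covariance $\Sigma$, let $X'$ be an independent copy, and put $X_t=tX+\sqrt{1-t^2}X'$. For smooth Lipschitz $G$, the covariance formula states that
\begin{equation}\label{e:cov}
\Var G(X)=\int_0^1\sum_{a,b}\Sigma_{ab}\,\E[\partial_aG(X)\partial_bG(X_t)]\,dt.
\end{equation}
For bounded $U,U'\ge0$, Nelson's hypercontractive inequality gives
\begin{equation}\label{e:hyp}
\E[U(X)U'(X_t)]\le\|U(X)\|_{1+t}\|U'(X)\|_{1+t}.
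\end{equation}

Let $n=\lfloor|v|^{1/2}\rfloor$ and $u=v/(2n)$. Let $\tau f=f(\cdot+u)$, and put
\[
S=\max_{|j|\le n}T_\Gamma\circ\tau^j,\qquad\bar S=\frac1n\sum_{k=1}^nS\circ\tau^k,\qquad\sigma^2=\bar\kappa(|u|)+\frac{12}{\log n}.
\]
Then $T_\Gamma\le\bar S\le T_{\Gamma^v}$. We claim that there is a number $\mu$ with
\begin{equation}\label{e:conc}
\P(|\bar S-\mu|>4j\sigma)\le2\max(2^{-j},n^{-1/2})\qquad\text{for all integers }j\ge0.
\end{equation}
It suffices to prove this when $S$ is replaced by a smooth approximation and $\mu$ is a median of the resulting $\bar S$. One can then pass to the limit along a subsequence on which the medians converge.

Divide the plane into the strips $H_j=\{x:j\le\langle x,u\rangle/|u|^2<j+1\}$. By stationarity and \eqref{e:lip},
\begin{equation}\label{e:deloc}
\E\sum_{x\in H_j,\,i}|\partial_{x,i}\bar S|\le\frac1n\sum_{k=1}^n\E\sum_{x\in H_{j-k},\,i}|\partial_{x,i}S|\le\frac1n.
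\end{equation}
Let $a\ge\mu$, and suppose that $V^2:=\P(\bar S>a)\ge n^{-1/2}$. Choose a smooth function $g$ with $0\le g'\le1$ that vanishes on $(-\infty,a]$ and is at least $2\sigma$ on $[a+4\sigma,\infty)$. Put $G=g(\bar S)$ and\[
U_j=\sum_{x\in H_j,\,i}|\partial_{x,i}G|,\qquad U=\sum_jU_j\le\mathbf 1_{\{\bar S>a\}}.
\]
Then $\|U\|_2\le V$, and \eqref{e:deloc} gives $\|U_j\|_2\le n^{-1/2}\le n^{-1/4}V$. Since $\sum_jU_j^{1+t}\le U^{1+t}$,
\[
\sum_j\|U_j\|_{1+t}^2\le\max_j\|U_j\|_2^{1-t}\;\E[U^{1+t}]\le n^{-(1-t)/4}V^2.
\]

In \eqref{e:cov}, pairs of coordinates whose strips are neither equal nor adjacent contribute at most $\bar\kappa(|u|)V^2$. By \eqref{e:hyp}, the remaining pairs contribute at most
\[
3V^2\int_0^1n^{-(1-t)/4}\,dt\le\frac{12V^2}{\log n}.
\]
So $\Var G\le\sigma^2V^2$. On the other hand $\P(G=0)\ge1/2$, so $\Var G\ge2\sigma^2\,\P(\bar S>a+4\sigma)$. Hence
\[
\P(\bar S>a+4\sigma)\le\tfrac12\P(\bar S>a).
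\]
Iterating, and arguing in the same way for $-\bar S$, we obtain \eqref{e:conc}.

By \eqref{e:weak}, $\sigma\log\log|v|\to0$. So for large $|v|$, uniformly in $\Gamma$,
\[
\P(|\bar S-\mu|>\delta/3)<(\log|v|)^{-A}.
\]
If $\P(\Cc_\ell(\Gamma))\ge(\log|v|)^{-A}$, then $\bar S\ge T_\Gamma$ forces $\mu\ge\ell-\delta/3$. Therefore $T_{\Gamma^v}\ge\bar S>\ell-\delta$ with probability at least $1-(\log|v|)^{-A}$. The same argument applies to $-\Phi$. \qed

\subsection{Proof of Proposition \ref{p:dec}}

This inequality is a version of Muirhead's sprinkled decoupling inequality \cite{Mui}, with an error term of the Gaussian form suggested there. The proof combines Slepian's interpolation with a time-dependent test function, in the spirit of \cite{BGL}.

Let $\kappa_0=\bar\kappa(d)$. Let $S_1(X^1)$ and $S_2(X^2)$ be smooth approximations of $T_{\Gamma_1}$ and $T_{\Gamma_2}$, where $X^1,X^2$ are the vectors of field values involved. For $t\in[0,1]$, let $\E_t$ denote expectation for the Gaussian law with the same two marginals and with the cross-covariances $\Sigma_{ab}$ multiplied by $t$. Put
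\[
\Delta_i=(\ell-S_i)_+,\qquad \nu_t=(2-t)\kappa_0,\qquad \Psi_t=\exp\Big(-\frac{\Delta_1^2+\Delta_2^2}{2\nu_t}\Big).
\]
Gaussian integration by parts gives
\[
\frac d{dt}\E_t[\Psi_t]=\frac1{\nu_t^2}\,\E_t\Big[\Psi_t\Big(\Delta_1\Delta_2\sum_{a,b}\Sigma_{ab}\,\partial_aS_1\,\partial_bS_2-\frac{\kappa_0}2(\Delta_1^2+\Delta_2^2)\Big)\Big].
\]
By \eqref{e:lip} the double sum is at most $\kappa_0$, so the derivative is non-positive. Hence
\[
\E_1[\Psi_1]\le\E_0[\Psi_0]=\prod_{i=1,2}\E\big[e^{-\Delta_i^2/(4\kappa_0)}\big].
\]
By bounded convergence, this inequality holds with $S_i=T_{\Gamma_i}$.

On $\Cc_\ell(\Gamma_1)\cap\Cc_\ell(\Gamma_2)$ we have $\Psi_1=1$. Outside $\Cc_{\ell-\delta}(\Gamma_i)$ we have $\Delta_i\ge\delta$. The proposition follows. \qed

\end{document}
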